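\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb}

\DeclareMathOperator{\ot}{ot}
\DeclareMathOperator{\stem}{stem}
\newcommand{\PP}{\mathbb P}
\newcommand{\CC}{\mathbb C}
\newcommand{\LL}{\mathbb L}
\newcommand{\X}{\mathcal X}
\newcommand{\SP}{\mathrm{SP}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{claim}[lemma]{Claim}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}

\begin{document}

\title{The Specker property at every aleph}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Starting from a huge cardinal, we construct a model of ZF in which, for every aleph $\eta$, the power set of $\eta$ is the union of countably many sets of cardinality $\eta$. This solves Specker's problem. In the same model every set is a countable union of well-orderable sets, and every aleph has cofinality $\omega$.
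\end{abstract}

\maketitle

\section{Introduction}

Without the Axiom of Choice, a power set can be a small union of small sets. An infinite well-ordered cardinal $\eta$ has the \emph{Specker property}, written $\SP(\eta)$, if there is a sequence $\langle A_n:n<\omega\rangle$ of sets of cardinality $\eta$ whose union is $P(\eta)$. \emph{Specker's problem}, which goes back to Specker's 1957 study of alternatives to the Axiom of Choice \cite{specker}, asks whether ZF is consistent with ``$\SP(\eta)$ holds for every aleph $\eta$''.

Feferman and Levy \cite{feferman-levy} built a model of $\SP(\aleph_0)$ without using large cardinals. The global statement is far more demanding. Since $P(\eta)$ maps onto $\eta^+$, the property $\SP(\eta)$ makes $\eta^+$ a countable union of sets of size at most $\eta$, and so makes $\eta^+$ singular. A positive solution therefore requires a model in which all successor cardinals are singular. Gitik \cite{gitik-singular} obtained a model in which all uncountable cardinals are singular, from a proper class of strongly compact cardinals.

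The strongest earlier results on Specker's problem known to us are due to Apter and Gitik \cite{apter-gitik}, who constructed two models from large cardinals. In the first, $\SP(\eta)$ holds for all successor cardinals $\eta$. In the second, it holds for all limit cardinals and for certain successor cardinals. They left the full problem open, and it is still treated as open in Saveliev's note \cite{saveliev}.

We prove that the answer is positive, relative to a huge cardinal. In our model all sets, and not only power sets of ordinals, are countable unions of well-orderable sets, and all uncountable cardinals are singular. The last property alone implies the consistency of the Axiom of Determinacy, by work of Busche and Schindler \cite{busche-schindler}, so the theorem needs substantial large cardinals. We do not claim that hugeness is optimal.

The method comes from the paper of Cummings, Friedman and Golshani \cite{cfg} on the failure of weak covering over HOD. They collapse the successors of club many cardinals by supercompact Radin forcing, and pass to a projected forcing which retains the measures but loses the collapsing maps. Permutations then show that the quotient is homogeneous, so that definable sets of ordinals lie in the projected extension. We apply this idea to an infinite sequence of Radin forcings
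\[
 \PP_0\longleftarrow\PP_1\longleftarrow\PP_2\longleftarrow\cdots,
\]
each a projected version of the next. All of them add the same club $\langle\gamma_i:i<\kappa\rangle$. For every limit $\delta$, the forcing $\PP_n$ collapses $\gamma_{\delta+n}$ to $\gamma_\delta$ and keeps $\gamma_{\delta+\omega}$ a strong limit. Homogeneity lets us put the whole sequence of extensions into a model of ZF without creating further sets of ordinals. In that model the successor of $\gamma_\delta$ is $\gamma_{\delta+\omega}$, and the $n^{\rm th}$ extension supplies the $n^{\rm th}$ piece of $P(\gamma_\delta)$. The main new ingredient is a system of measures for which such a sequence of projections exists.

Radin forcing was introduced in \cite{radin}. Its supercompact version and the notion of weak projection are due to Foreman and Woodin \cite{foreman-woodin}. Supercompact Radin forcing was used to build choiceless models by Gitik \cite{gitik-regular}, and later by Hayut and Karagila \cite{hayut-karagila} and by Gitik, Hayut and Karagila \cite{ghk}. Like \cite{ghk}, which follows a presentation by Krueger, we use coherent sequences of measures in the spirit of Mitchell \cite{mitchell}. Our proofs of the Prikry lemma and of preservation of regularity adapt the standard ones, and we give them in full.

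Throughout, ``cardinal'' means ``well-ordered cardinal'', and limit ordinals are nonzero. We write $f[A]$ for a pointwise image, $\PP\downarrow p$ for the set of conditions below $p$, and $W_\alpha$ or $(W)_\alpha$ for the sets of rank less than $\alpha$ in a model $W$. For ultrafilters $U$ and $U'$, the product $U\otimes U'$ consists of the sets $E$ such that $\{d:\{y:(d,y)\in E\}\in U'\}\in U$. A cardinal $\Omega$ is \emph{huge} if it is the critical point of an elementary $j:V\to M$ with ${}^{j(\Omega)}M\subseteq M$.

\section{Preliminaries on the Feferman--Levy model and Radin forcing}

This section is informal. It explains the definitions of Section \ref{radin}, and the proofs do not depend on it.

\subsection{The Feferman--Levy model}

The Feferman--Levy model is assembled from an increasing sequence of models of ZFC, the $n^{\rm th}$ of which makes $\aleph_n^V$ countable. Three facts give $\SP(\aleph_0)$:
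\begin{itemize}
\item the reals of each model become countable in a later one;
\item the sequence of these sets of reals belongs to the final model;
\item every real of the final model occurs at some finite stage.
\end{itemize}
We want a sequence of models with the corresponding properties at all cardinals simultaneously. The cardinals onto which we must collapse are singular, so Levy collapses will be useful only at $\omega$.

\subsection{Filling the gaps in a Radin club}

Supercompact Radin forcing on $P_\kappa\lambda$ adds a continuous increasing sequence of sets $x_i\in P_\kappa\lambda$, and the ordinals $\gamma_i=x_i\cap\kappa$ form a club. For limit $\delta$ the set $x_\delta$ is the union of its predecessors, so $|x_\delta|^V$ is collapsed to $\gamma_\delta$. However $|x_\delta|^V<\gamma_{\delta+1}$, and the cardinals between $|x_\delta|^V$ and $\gamma_{\delta+\omega}$ survive.

We will use cardinals $\kappa=\lambda_0<\lambda_1<\cdots$, and arrange that in the forcing for $P_\kappa\lambda_n$ the set $x_\delta$ has size exactly $\gamma_{\delta+n}$. A condition which specifies $x_\delta$ must then specify the next $n$ points of the club, along with the information which those points carry in the earlier forcings. We collect all this in a single object called a \emph{limit node}.

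For example, a limit node of level $1$ consists of cardinals $\alpha<\beta<\kappa$ and a set $z\subseteq[\lambda_0,\lambda_1)$ of size $\beta$. Its projection to level $0$ consists of the two consecutive points $\alpha$ and $\beta$. At level $1$ these points are chosen together, by one measure. At level $0$ they are chosen one after the other. For the projected sequence to be generic, we need the measure on limit nodes of level $1$ to project to the \emph{product} of two measures of level $0$. This requirement, imposed at all levels, is property (M4) below.

\section{Supercompact Radin forcing with levels}\label{radin}

\subsection{Nodes}

The following definitions depend on two sets $S$ and $L$ of inaccessible cardinals, not necessarily disjoint, which will be chosen in Lemma \ref{existence}.

\begin{definition}
A \emph{frame of level $n$ at $\alpha$} is a strictly increasing sequence $c=\langle c_0,\dots,c_n\rangle$ of inaccessible cardinals with $c_0=\alpha$. For $1\le k\le n$, its $k^{\rm th}$ \emph{layer} is the interval $[c_{k-1},c_k)$. It is an \emph{$E$-frame} if $c_1,\dots,c_n\in E$. It is \emph{good} if it is an $S$-frame and $c_0\in L$.
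\end{definition}

\begin{definition}
We define the set $\X(c)$ of \emph{nodes} of a frame $c$, and a relation $\prec$ on it, by recursion on the level. Each node $b$ is either a \emph{successor node} or a \emph{limit node}, and has an associated cardinal $\kappa_b$ and set $x_b$. A limit node also has a frame $c^b$.

For $c=\langle\alpha\rangle$, the successor nodes are the pairs $(\rho,0)$ with $\rho\in S\cap\alpha$, and the limit nodes are the pairs $(\rho,1)$ with $\rho\in L\cap\alpha$. We put $\kappa_b=x_b=\rho$, and $c^b=\langle\rho\rangle$ for limit nodes. We let $b\prec a$ if and only if $\kappa_b<\kappa_a$.

Now let $c=e^\frown\langle\rho\rangle$, where $e$ has level $n$.
\begin{itemize}
\item A successor node of $c$ is a pair $b=(d,z)$, where $d$ is a successor node of $e$, $z\subseteq[e_n,\rho)$ and $|z|<c_0$. We put $\pi(b)=\{d\}$.
\item A limit node of $c$ is a triple $b=(d,y,z)$, where $d$ is a limit node of $e$, $y$ is a successor node of $e$, $d\prec y$, $z\subseteq[e_n,\rho)$ and $|z|=\kappa_y$. We put $\pi(b)=\{d,y\}$ and $c^b={c^d}^\frown\langle\kappa_y\rangle$.
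\end{itemize}
In both cases $b^-=d$, $z_b=z$, $\kappa_b=\kappa_d$ and $x_b=x_d\cup z$. We let $b\prec a$ if and only if every member of $\pi(b)$ is $\prec a^-$, $z_b\subseteq z_a$, and $|z_b|<\kappa_a$.
\end{definition}

Thus a node is a finite array whose entries are nodes of level $0$ and subsets of layers. Induction on the level $n$ of $c$ gives the following facts.
\begin{itemize}
\item $b\prec a$ if and only if every level $0$ node $d$ occurring in $b$ has $\kappa_d<\kappa_a$, and every subset of a layer occurring in $b$ is a subset of $x_a$ of size less than $\kappa_a$.
\item Consequently $\prec$ is a strict partial order, and $a$ has at most $2^{|x_a|}$ predecessors. If $b\prec a$ then $x_b\subseteq x_a$ and $|x_b|<\kappa_a$.
\item If $a$ is a limit node then $c^a$ is a good frame at $\kappa_a$ with entries below $c_0$, and $x_a$ meets the $k^{\rm th}$ layer of $c$ in a set of size $c^a_k$.
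\item $|\X(c)|\le c_n$, and $\X(c)$ depends only on $c$, $S\cap c_0$ and $L\cap c_0$.
\end{itemize}

We adjoin a formal limit node $\top=\top_c$ above all members of $\X(c)$, with $\kappa_\top=c_0$, $x_\top=c_n$ and $c^\top=c$. If $c=e^\frown\langle\rho\rangle$, we let $\top_c^-=\top_e$ and let $z_\top$ be the last layer. A \emph{stem} is a finite $\prec$-chain in $\X(c)$. For a stem $u$, the notation $u\prec b$ means that all members of $u$ are below $b$.

\begin{definition}
Let $a$ and $a'$ be limit nodes, possibly formal and possibly of different frames, with $c^a=c^{a'}$. A \emph{type changing map} from $a$ to $a'$ is a bijection $h:x_a\to x_{a'}$ which is the identity on $\kappa_a$, and for each $k$ sends the part of $x_a$ in the $k^{\rm th}$ layer onto the part of $x_{a'}$ in the $k^{\rm th}$ layer. For $b\prec a$, the node $h(b)$ is obtained by replacing every subset $z$ of a layer occurring in $b$ by $h[z]$.
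\end{definition}

Such maps always exist. Each of them induces an isomorphism between the nodes below $a$ and the nodes below $a'$, which fixes all level $0$ entries and commutes with $\pi$. It restricts to a type changing map from $a^-$ to $(a')^-$, and to one from $b$ to $h(b)$ for every limit node $b\prec a$.

\subsection{Measure systems}

\begin{definition}
A \emph{measure system} consists of sets $S$ and $L$ as above, ordinals $o(\alpha)>0$ for $\alpha\in L$, and ultrafilters $U(c,\xi)$ on $\X(c)$ for good $c$ and $\xi<o(c_0)$, satisfying (M1)--(M5).
\begin{enumerate}
\item[(M1)] $U(c,\xi)$ is $c_0$-complete. It is \emph{fine}: it contains $\{a:b\prec a\}$ for each $b$. It is \emph{normal}: if it contains $A_b$ for each $b$, then it contains $\{a:\forall b\prec a\ (a\in A_b)\}$.
\item[(M2)] Each type changing map from $\top_c$ to itself fixes $U(c,\xi)$-almost every node.
\item[(M3)] $U(c,0)$ concentrates on successor nodes. For $\xi>0$, $U(c,\xi)$ concentrates on limit nodes.
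\item[(M4)] Let $c=e^\frown\langle\rho\rangle$. The map $(d,z)\mapsto d$ sends $U(c,0)$ to $U(e,0)$. For $\xi>0$, the map $(d,y,z)\mapsto(d,y)$ sends $U(c,\xi)$ to $U(e,\xi)\otimes U(e,0)$.
\end{enumerate}
For a limit node $a$ with a good frame and $\xi<o(\kappa_a)$, let $U^a_\xi$ be the image of $U(c^a,\xi)$ under a type changing map from $\top_{c^a}$ to $a$. By (M2) the choice of map is irrelevant. We write $B\in U^a_\xi$ when $\{b\in B:b\prec a\}\in U^a_\xi$, and call $B$ \emph{$a$-large} if this holds for all $\xi<o(\kappa_a)$.
\begin{enumerate}
\item[(M5)] For $\xi>0$ and $B\subseteq\X(c)$, we have $B\in\bigcap_{\zeta<\xi}U(c,\zeta)$ if and only if $B$ is $a$-large for $U(c,\xi)$-almost all $a$.
\end{enumerate}
\end{definition}

A type changing map from $a$ to $a'$ sends $U^a_\xi$ to $U^{a'}_\xi$. It follows that (M1) and (M3)--(M5) transfer to the ultrafilters $U^a_\xi$ on the nodes below $a$, with $U^{a^-}_\xi$ in the role of $U(e,\xi)$. We use two further consequences without comment.

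First, normality holds for families indexed by stems. That is, if $A_u\in U^a_\xi$ for all stems $u\prec a$, then $\{b:\forall u\prec b\ (b\in A_u)\}\in U^a_\xi$. The reason is that fewer than $\kappa_a$ stems have a given largest element. In particular, a function which assigns a stem $u\prec b$ to each $b$ is constant almost everywhere.

Second, each $\eta\in x_a$ belongs to $x_b$ for almost all $b\prec a$. For $\eta<\kappa_a$ this follows from completeness, because fineness prevents $\kappa_b$ from being constant almost everywhere. For $\eta$ in a layer, apply fineness to a successor node $d\prec a$ with $\eta\in x_d$.

The next lemma is the only place where hugeness is used. Its proof combines Mitchell's argument with maximal coherent sequences and the familiar device, going back to Kunen, of generating an ultrafilter $U$ by a point of $\bigcap j[U]$.

\begin{lemma}\label{existence}
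Let $\Omega$ be huge. There is a measure system with $S,L\subseteq\Omega$, such that $S$ is unbounded in $\Omega$ and $o(\kappa)=(2^\kappa)^+$ for some $\kappa\in L$.
\end{lemma}

\begin{proof}
Let $j:V\to M$ witness hugeness, and let $\Omega'=j(\Omega)$. Then $\Omega'$ is inaccessible and $V_{\Omega'+1}\subseteq M$.

Let $L_0$ be the set of inaccessible $\alpha<\Omega$ for which there is a sequence $\langle\mu^\alpha_\theta:\alpha\le\theta<\Omega\rangle$ of normal fine measures on the sets $P_\alpha\theta$, each projecting to the earlier ones. Choose such a sequence for each $\alpha\in L_0$, and let $D^\alpha$ be the normal measure on $\alpha$ to which its members project. The measures derived from $j$ show that $\Omega\in j(L_0)$. Let $D=j(\alpha\mapsto D^\alpha)(\Omega)$. This is a normal measure on $\Omega$ in $V$.

We build the system by recursion on $\alpha<\Omega$, together with sets $E_\alpha\in D$ for $\alpha\in L$. The ultrafilters at $\alpha$ will be defined for all $E_\alpha$-frames at $\alpha$. Put
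\begin{align*}
\alpha\in S&\iff \alpha\text{ is inaccessible and }\alpha\in E_\beta\text{ for all }\beta\in L\cap\alpha,\\
\alpha\in L&\iff \alpha\in L_0\text{ and }S\cap\alpha\in D^\alpha.
\end{align*}
The first clause ensures that every good frame at $\beta$ is an $E_\beta$-frame. Hence, at stage $\alpha$, largeness is already defined for every limit node in $\X(c)$ when $c$ is a frame at $\alpha$.

Suppose that $\alpha\in L$. Let $E_{\alpha,0}$ be the set of inaccessibles in $(\alpha,\Omega)$, and let $c$ be an $E_{\alpha,0}$-frame of level $n$ at $\alpha$. The map $b\mapsto x_b$ identifies the successor nodes of $c$ with the sets $x\in P_\alpha c_n$ such that $x\cap\alpha\in S$. Let $U(c,0)$ be the ultrafilter corresponding to $\mu^\alpha_{c_n}$. Properties (M1)--(M4) for $\xi=0$ are standard properties of normal fine measures.

For $\xi>0$ choose, if possible, a set $E_{\alpha,\xi}\in D$ contained in $\bigcap_{\zeta<\xi}E_{\alpha,\zeta}$, and ultrafilters $U(c,\xi)$ for the $E_{\alpha,\xi}$-frames at $\alpha$, so that (M1)--(M5) hold for $\xi$ and these frames. Stop when this is impossible, or on reaching $\xi=(2^\alpha)^+$. Let $o(\alpha)$ be the stage at which we stop, and let $E_\alpha=\bigcap_{\xi<o(\alpha)}E_{\alpha,\xi}$.

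This defines a measure system, and $S\in D$ by normality of $D$. Since $j(S)\cap\Omega=S$, we have $\Omega\in j(L)$. Let $\xi=j(o)(\Omega)$. By elementarity it suffices to show that $\xi=(2^\Omega)^+$, and for this we show that in $M$ the construction at $\Omega$ can be continued for another step.

Write $U^*(c,\zeta)$, for $\zeta<\xi$, for the ultrafilters at $\Omega$ constructed in $M$, and let $E^*=j(\alpha\mapsto E_\alpha)(\Omega)$. For a frame $c$ at $\Omega$ with entries below $\Omega'$, the set $\X(c)$ and its subsets are the same in $V$ and $M$. The map $y\mapsto\kappa_y$ sends $U^*(c,0)$ to $D$.

We define a tree of such frames $c$, and for each $c$ of level $n$ in the tree a limit node $a_c\in j(\X(c))$, with
\[
 c^{a_c}=c\qquad\text{and}\qquad x_{a_c}=j[c_n].
\]
The root is $\langle\Omega\rangle$, and $a_{\langle\Omega\rangle}=(\Omega,1)$. Given $c$ and $a_c$, let
\[
 Y_c=\bigcap\{j(F)(a_c): F\text{ is a function from }\X(c)\text{ to }U^*(c,0)\}.
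\]
We are intersecting at most $2^{c_n}<\Omega'$ sets, and the family of these sets lies in $M$. So $Y_c\in j(U^*(c,0))$, and $K_c=\{\kappa_y:y\in Y_c\}$ belongs to $j(D)$. By fineness and (M3), the members of $Y_c$ are successor nodes above $a_c$. For each $\rho\in K_c$ choose $y\in Y_c$ with $\kappa_y=\rho$, put $c^\frown\langle\rho\rangle$ in the tree, and let
\[
 a_{c^\frown\langle\rho\rangle}=(a_c,\ y,\ j[\rho\setminus c_n]).
\]

The function $c\mapsto K_c$ is in $M$. Since $j(D)$ is normal in $M$, the set
\[
 E=\{\rho\in E^*\cap j(S):\rho\in K_c\text{ for all $c$ in the tree with }\max c<\rho\}
\]
is in $j(D)$. Every $E$-frame $c$ at $\Omega$ is in the tree, and for these frames we define
\[
 T(c)=\{B\subseteq\X(c):a_c\in j(B)\}.
\]
The function $T$ belongs to $M$. We check that it satisfies the requirements for stage $\xi$. These have the same meaning in $V$ and $M$, since the two models have the same ultrafilters for good frames in $V_\Omega$.

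In $M$ the map $j\restriction c_n$ is a type changing map from $\top_c$ to $a_c$. It sends each $b\in\X(c)$ to $j(b)$, because the sets occurring in $b$ have size less than $\Omega$. So the nodes below $a_c$ are exactly the nodes $j(b)$, and (M1) follows. Moreover the preimage of $j(B)$ under this map is $B$. Hence $j(B)$ is $a_c$-large in $M$ if and only if $B\in U^*(c,\zeta)$ for all $\zeta<\xi$, which is (M5). Property (M3) holds because $a_c$ is a limit node.

Let $c=e^\frown\langle\rho\rangle$ and $a_c=(a_e,y,z)$. If $B\in T(e)\otimes U^*(e,0)$, choose $F:\X(e)\to U^*(e,0)$ such that $F(d)=\{y':(d,y')\in B\}$ for $T(e)$-almost all $d$. Then $y\in j(F)(a_e)$, so $(a_e,y)\in j(B)$. This proves (M4).

Finally, (M2) is trivial at level $0$ and follows by induction at higher levels. Indeed, let $h$ be a type changing map from $\top_c$ to itself. Then $j(h)$ fixes $a_e$ by the induction hypothesis. It fixes $y$, by (M2) for $U^*(e,0)$ and the definition of $Y_e$. It maps $z$ onto itself because $h$ permutes the last layer.
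\end{proof}

For the rest of the paper fix $\Omega$, a measure system and a cardinal $\kappa$ as in Lemma \ref{existence}. Let $\lambda_0=\kappa$, and choose $\lambda_1<\lambda_2<\cdots$ in $S$ above $\kappa$. Let $\X_n=\X(\langle\lambda_0,\dots,\lambda_n\rangle)$.

\subsection{The forcing of level $n$}

In this subsection $n$ is fixed and nodes are taken from $\X_n\cup\{\top\}$.

Let $s$ be a stem. A node $b\in\X_n\setminus s$ lies \emph{directly below $a$} if $s\cup\{b\}$ is a chain and $a$ is the least member of $s\cup\{\top\}$ above $b$. The node $b$ \emph{fits} $s$ if it lies directly below a limit node. A set $A\subseteq\X_n$ is \emph{$s$-large} if it is $a$-large for every limit node $a\in s\cup\{\top\}$. It is \emph{coherent} if it is $b$-large for every limit node $b\in A$.

\begin{definition}
A condition in $\PP_n$ is a pair $(s,A)$, where $s$ is a stem and $A$ is a coherent $s$-large set of nodes which fit $s$. We put $(t,B)\le(s,A)$ if $s\subseteq t$, $t\setminus s\subseteq A$ and $B\subseteq A$. If also $s=t$, the extension is \emph{direct} and we write $(t,B)\le^*(s,A)$.
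\end{definition}

\begin{lemma}\label{basic}
\leavevmode
\begin{enumerate}
\item If $A$ is $s$-large, then $(s,A')$ is a condition for some $A'\subseteq A$.
\item Let $(s,A)$ be a condition, and let $t\supseteq s$ be a stem with $t\setminus s\subseteq A$. Then $A$ is $t$-large and $(s,A)$ has an extension with stem $t$. For any condition $(t,B)$, the pair $(t,A\cap B)$ is a condition extending both $(s,A)$ and $(t,B)$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (1), let $A^\circ$ consist of the successor nodes in $A$ and the limit nodes $b\in A$ such that $A$ is $b$-large. By (M3) and (M5), $A^\circ$ is $a$-large whenever $A$ is. So $A^\circ$ is coherent and $s$-large. Let $A'$ be the set of its members which fit $s$. If a limit node $a$ belongs to $s\cup\{\top\}$ or fits $s$, then by fineness the nodes fitting $s$ form an $a$-large set. Hence $A'$ is as required. Part (2) follows from (1) and the definition of coherence.
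\end{proof}

If $G_n$ is $\PP_n$-generic, let $\Gamma_n$ be the union of the stems of its members. This is a chain. By Lemma \ref{basic}(2), a condition $(s,A)$ with $s\subseteq\Gamma_n\subseteq s\cup A$ is compatible with all members of $G_n$. So $G_n$ consists of exactly these conditions, and $V[G_n]=V[\Gamma_n]$.

The next lemma is the combinatorial core of the Prikry lemma.

\begin{lemma}\label{amalgamation}
Let $t$ be a stem, let $a\in t\cup\{\top\}$ be a limit node, and let $\xi<o(\kappa_a)$. Suppose that a condition $q_b=(t\cup\{b\},A_b)$ is given for $U^a_\xi$-almost every $b$. Then there is a condition $q$ with stem $t$ such that each extension of $q$ is compatible with some $q_b$.

If $\xi>0$ and every member of $\bigcap_{\zeta<\xi}U^a_\zeta$ is $a$-large, then $q$ can be chosen so that each extension of $q$ is compatible with conditions $q_b$ for which $\kappa_b$ is arbitrarily large below $\kappa_a$.
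\end{lemma}

\begin{proof}
Let $u=\{d\in t:d\prec a\}$ and $I=\{d:u\prec d\prec a\}$. Let
\[
 B=\{d\prec a:d\in A_b\text{ for $U^a_\xi$-almost all }b\}.
\]
By normality there is $Y\in U^a_\xi$, with $Y\subseteq I$, such that for $b\in Y$ the condition $q_b$ is defined and the sets $A_b$ and $B$ agree below $b$. So $B$ is large at every limit node in $u\cup Y$. By (M5), $B\in U^a_\zeta$ for all $\zeta<\xi$.

Let $Z$ be the set of limit nodes $d\in I$ such that $Y\in U^d_\eta$ for some $\eta<o(\kappa_d)$. Applying (M5) to the complement of $Y$, we see that $Z\in U^a_\zeta$ whenever $\xi<\zeta<o(\kappa_a)$. Thus $B\cup Y\cup Z$ is $a$-large.

Let $\Delta=\{d:\forall b\in Y\ (b\prec d\Rightarrow d\in A_b)\}$. This set contains all nodes below members of $u$, and it is $a$-large by normality. If $a'\in t\cup\{\top\}$ is a limit node above $a$, then $\Delta$ is $a'$-large because $|Y|\le2^{|x_a|}<\kappa_{a'}$. Therefore
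\[
 E=\Delta\cap\bigl(B\cup Y\cup Z\cup\{d:a\prec d\}\bigr)
\]
is $t$-large. Let $q=(t,E')$ be a condition with $E'\subseteq E$.

Suppose that $r=(v,F)\le q$. Let $d$ be the least member of $v\cup\{\top\}$ which is above $u$ and is not in $B$. Then $d=a$ or $d\in Y\cup Z$. If $d\in Y$, let $b=d$. Otherwise $Y$ belongs to one of the ultrafilters at $d$, and we choose $b\in Y\cap F$ lying directly below $d$ with respect to $v$. In either case $r$ has an extension $r'$ with stem $v\cup\{b\}$.

Consider a member of $v\setminus t$ other than $b$. If it is below $b$, then it is in $B$ and hence in $A_b$. If it is above $b$, then it is in $A_b$ because it is in $\Delta$. By Lemma \ref{basic}(2), $r'$ is compatible with $q_b$.

Under the additional hypothesis $B$ is $a$-large, so we may omit $Y$ and $Z$ from the definition of $E$. Then $d=a$ in the argument above, and almost every $b$ will serve.
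\end{proof}

\begin{lemma}\label{prikry}
Every $p\in\PP_n$ has, for each sentence $\varphi$, a direct extension deciding $\varphi$.
\end{lemma}

\begin{proof}
For a stem $t$, let $f(t)=1$ if some condition with stem $t$ forces $\varphi$, let $f(t)=0$ if some such condition forces $\neg\varphi$, and let $f(t)=2$ otherwise. This is well defined by Lemma \ref{basic}(2). By the same lemma it is enough to prove $f(s)\ne2$, where $s=\stem(p)$.

Let $a\in s\cup\{\top\}$ be a limit node. For each stem $u\prec a$ and each $\xi<o(\kappa_a)$, choose a set $A^a_{u,\xi}\in U^a_\xi$ of nodes between $u$ and $a$ on which the function
\[
 b\mapsto f\bigl(u\cup\{b\}\cup\{d\in s:a\preceq d\}\bigr)
\]
is constant. The set $A^a=\{b\prec a:\forall u\prec b\ \exists\xi\ (b\in A^a_{u,\xi})\}$ is $a$-large by normality. Choose $(s,A)\le^*p$ such that every member of $A$ lying directly below $a$ is in $A^a$, for each such $a$.

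Let $t$ have minimal size among the stems of extensions of $(s,A)$ with $f(t)\ne2$, and suppose that $t\ne s$. Let $b$ be the largest member of $t\setminus s$, lying directly below $a\in s\cup\{\top\}$, and let $u$ be the part of $t$ below $b$. Then $b\in A^a_{u,\xi}$ for some $\xi$. So for every $b'\in A^a_{u,\xi}$ there is a condition with stem $(t\setminus\{b\})\cup\{b'\}$ which decides $\varphi$ in the direction $f(t)$. Lemma \ref{amalgamation} gives a condition with stem $t\setminus\{b\}$ deciding $\varphi$. This contradicts the choice of $t$.
\end{proof}

If $a$ belongs to the stem of $p=(s,A)$, define the \emph{lower part}
\[
 p_{\le a}=(\{d\in s:d\preceq a\},\{d\in A:d\prec a\}),
\]
and let the \emph{upper part} $p_{>a}$ consist of the remaining portions of $s$ and $A$. Let $\LL_a$ be the set of all lower parts at $a$, ordered in the same way as conditions. Then $|\LL_a|\le2^{2^{|x_a|}}$. By fineness, the coordinatewise union $\ell^\frown w$ of any lower part $\ell$ and any upper part $w$ at $a$ is a condition. So the conditions with $a$ in their stem form a product.

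\begin{lemma}\label{factor}
Let $a\in\stem(p)$, and let $\varphi_i$ for $i<\kappa_a$ be sentences. There is a direct extension of $p$ of the form ${p_{\le a}}^\frown w$ such that, for every $i$, the set of $\ell\in\LL_a$ for which $\ell^\frown w$ decides $\varphi_i$ is dense below $p_{\le a}$.
\end{lemma}

\begin{proof}
For each $i$ and each $\ell\le p_{\le a}$, choose a direct extension of $\ell^\frown p_{>a}$ which decides $\varphi_i$. Intersect the large sets in the upper parts of all these conditions. For every limit node $b\succ a$, the cardinal $\kappa_b$ is inaccessible and greater than $|x_a|$. By completeness the intersection is therefore still large and coherent, and it gives the required upper part $w$.
\end{proof}

\begin{corollary}\label{counting}
Let $G_n$ be $\PP_n$-generic, and let $a\prec b$ be members of $\Gamma_n$. Then $2^{\kappa_a}<\kappa_b$ in $V[\Gamma_n]$.
\end{corollary}

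\begin{proof}
Let $\dot X$ name a subset $X$ of $\kappa_a$. By density, $G_n$ contains a condition ${p_{\le a}}^\frown w$ as in Lemma \ref{factor} for the sentences ``$i\in\dot X$''. Let $R$ be the set of pairs $(i,\ell)$ such that $\ell\le p_{\le a}$ and $\ell^\frown w\Vdash i\in\dot X$. Then
\[
 X=\{i:(i,q_{\le a})\in R\text{ for some $q\in G_n$ with }a\in\stem(q)\}.
\]
So $X$ is determined by a subset of $\kappa_a\times\LL_a$ which lies in $V$. There are fewer than $\kappa_b$ of these, since $\kappa_b$ is inaccessible in $V$ and exceeds $|x_a|$.
\end{proof}

The inequality in Corollary \ref{counting} is an inequality of ordinals. We do not need $\kappa_b$ to remain a cardinal. Likewise, we need to preserve the regularity of $\kappa$ only at level $0$.

\begin{lemma}\label{regular}
Forcing with $\PP_0$ preserves the regularity of $\kappa$.
\end{lemma}

\begin{proof}
The set $\X_0$ has $2^\kappa$ subsets and $o(\kappa)=(2^\kappa)^+$. So there is $\xi$ with $0<\xi<o(\kappa)$ such that every member of $\bigcap_{\zeta<\xi}U^\top_\zeta$ is $\top$-large.

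Suppose that $\rho<\kappa$ and that $p=(s,A)$ forces $\dot f:\rho\to\kappa$ to be unbounded. Let $b\in A$ with $s\prec b$ and $\kappa_b>\rho$. Apply Lemma \ref{factor} at $b$ to an extension of $p$ with stem $s\cup\{b\}$, and to the sentences ``$\dot f(i)\ge\kappa_b$'' for $i<\rho$. Some extension of the resulting condition forces one of these sentences. By the conclusion of that lemma, there is such an extension in which only the lower part is changed. We thus obtain $i_b<\rho$ and $q_b\le p$, with stem $t_b\cup\{b\}$ for some $t_b\prec b$, such that $q_b\Vdash\dot f(i_b)\ge\kappa_b$.

The pair $(t_b,i_b)$ has a constant value $(t,i)$ for $U^\top_\xi$-almost all $b$. Let $q$ be given by the second part of Lemma \ref{amalgamation}. It is compatible with $p$, so some common extension decides the value of $\dot f(i)$. That extension is compatible with some $q_b$ for which $\kappa_b$ exceeds the value, a contradiction.
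\end{proof}

\section{Projections between the levels}

For $B\subseteq\X_{n+1}$ let $\pi(B)=\bigcup_{b\in B}\pi(b)$. If $a$ is a limit node of level $n+1$, possibly $\top$, then (M3) and (M4) give the following two facts.
\begin{itemize}
\item If $B$ is $a$-large, then $\pi(B)$ is $a^-$-large.
\item If $A$ is $a^-$-large, then $\{b:\pi(b)\subseteq A\}$ is $a$-large.
\end{itemize}
If $t$ is a stem then so is $\pi(t)$, and its limit nodes are the nodes $a^-$ for limit $a\in t$. If $b$ lies directly below $a$ with respect to $t$, then the members of $\pi(b)$ lie directly below $a^-$ with respect to $\pi(t)$. It follows that
\[
 \pi(t,B)=(\pi(t),\pi(B))
\]
defines an order preserving map from $\PP_{n+1}$ to $\PP_n$. We write $\pi_m$ for the iterated projection from any level $n\ge m$ to level $m$.

For a successor node $b$, the set $\pi_0(b)$ is a single successor node. For a limit node $b$ of level $n$, it consists of a limit node followed by $n$ successor nodes, whose cardinals are the entries of $c^b$.

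\begin{definition}
$\PP$ is the disjoint union of the posets $\PP_n$. For $q\in\PP_n$ and $p\in\PP_m$, we put $q\le p$ if $n\ge m$ and $\pi_m(q)\le p$ in $\PP_m$.
\end{definition}

\subsection{Weak projections}

A stem is \emph{$k$-padded} if each of its limit nodes is immediately followed in it by at least $k$ successor nodes. A condition is $k$-padded if its stem is. Every condition has a $k$-padded extension of the same level, obtained by adding $k$ successor nodes directly below each limit node and below $\top$.

A \emph{lift} of a stem $v$ of level $n$ is a stem $t$ of level $n+1$ with $\pi(t)=v$. A lift of a $(k+1)$-padded stem is $k$-padded.

\begin{lemma}\label{lifting}
\leavevmode
\begin{enumerate}
\item If $r\in\PP_n$ is $1$-padded, there is $r'\in\PP_{n+1}$ such that $r'\le r$ and $\stem(r')$ is a lift of $\stem(r)$.
\item For every $p\in\PP_{n+1}$ there is $\bar p\le^*\pi(p)$ such that, whenever $r\in\PP_n$ is a $1$-padded extension of $\bar p$, the condition $r'$ in (1) can be chosen below $p$.
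\end{enumerate}
\end{lemma}

\begin{proof}
A $1$-padded stem splits into consecutive \emph{units}. Each limit node forms a unit together with the next node, and each remaining successor node is a unit by itself.

(1) Let $r=(v,A)$. Lift the units of $v$ in increasing order, choosing subsets $z$ of $[\lambda_n,\lambda_{n+1})$ and starting from the empty set. For a unit $\{d\}$, use $(d,z)$ with $z$ unchanged. For a unit $\{d,y\}$, enlarge $z$ to a set of size $\kappa_y$ and use $(d,y,z)$. This produces a lift $t'$ of $v$. The set $\{b:\pi(b)\subseteq A\}$ is $t'$-large, so Lemma \ref{basic}(1) supplies $r'$.

(2) Let $p=(t,B)$. Fix a limit node $a\in t\cup\{\top\}$, and let $B^a$ be the set of members of $B$ lying directly below $a$. We define $a^-$-large sets $A_u$ for the stems $u\prec a^-$.

Suppose that $u$ has a lift contained in $B^a$. Fix one such lift $u^*$, and let $B_u=\{b\in B^a:u^*\prec b\}$, which is $a$-large. For a limit node $d\prec a^-$ let
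\[
 Y_{u,d}=\{y:(d,y,z)\in B_u\text{ for some }z\}.
\]
Let $A_u$ consist of the successor nodes $d$ such that $(d,z)\in B_u$ for some $z$, and the limit nodes $d$ such that $Y_{u,d}\in U^{a^-}_0$. By (M4), $A_u$ is $a^-$-large. For each limit node $d\in A_u$, let $A_{u\cup\{d\}}$ consist of $Y_{u,d}$ together with all limit nodes. This does not conflict with the previous case, since a stem ending in a limit node has no lift. For all remaining stems let $A_u=\X_n$.

The set $A^a=\{d\prec a^-:\forall u\prec d\ (d\in A_u)\}$ is $a^-$-large. We claim that every $1$-padded stem contained in $A^a$ has a lift contained in $B^a$, and prove it by induction on the number of units. Suppose that the union $u$ of the earlier units has such a lift. If the next unit is $\{d\}$, then $d\in A_u$. If it is $\{d,y\}$, then $d\in A_u$ and $y\in Y_{u,d}$. In both cases the unit is $\pi(b)$ for some $b\in B_u$, and $u^*\cup\{b\}$ is the required lift.

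Choose $\bar p\le^*\pi(p)$ so that, for each $a$, all members of its large set lying directly below $a^-$ are in $A^a$. Let $r=(v,A)\le\bar p$ be $1$-padded. For each $a$, the members of $v\setminus\pi(t)$ lying directly below $a^-$ with respect to $\pi(t)$ form a $1$-padded stem, because $a^-$ is a limit node. Lift this stem into $B^a$. The union of $t$ with all these lifts is a lift $t'$ of $v$, and $t'\setminus t\subseteq B$. Now apply Lemma \ref{basic}(1) to the $t'$-large set $\{b\in B:\pi(b)\subseteq A\}$.
\end{proof}

\begin{corollary}\label{reduction}
Let $m\le k$ and $p\in\PP_k$. There is $p^{(m)}\le\pi_m(p)$ in $\PP_m$ with the following property. If $n\ge k$ and $r\in\PP_m$ is an $(n-m)$-padded extension of $p^{(m)}$, then $p$ and $r$ have a common extension $r'\in\PP_n$ with $\pi_m(\stem(r'))=\stem(r)$.
\end{corollary}

\begin{proof}
Let $p^{(k)}=p$, and obtain $p^{(l)}$ from $p^{(l+1)}$ by Lemma \ref{lifting}(2). Given $r$, lift it one level at a time. Use part (2) of the lemma until level $k$ is reached, and part (1) afterwards.
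\end{proof}

From now on $G$ is $\PP$-generic over $V$, and $G_n=G\cap\PP_n$. Conditions of arbitrarily high level are dense by Lemma \ref{lifting}(1), and $G$ is closed under projections. So $G_n$ is a filter on $\PP_n$. By Corollary \ref{reduction}, every dense open subset of $\PP_n$ is predense in $\PP$. Hence $G_n$ is $\PP_n$-generic over $V$. The associated chains satisfy $\pi(\Gamma_{n+1})=\Gamma_n$, so the models $V[\Gamma_n]$ increase with $n$.

\begin{lemma}\label{structure}
Let $C=\{\kappa_b:b\in\Gamma_0\}$.
\begin{enumerate}
\item $C$ is club in $\kappa$, with an increasing enumeration $\langle\gamma_i:i<\kappa\rangle$. The node of $\Gamma_0$ at $\gamma_i$ is a limit node if and only if $i$ is a limit ordinal.
\item If $\delta<\kappa$ is a limit ordinal, then $\gamma_{\delta+n}$ injects into $\gamma_\delta$ in $V[\Gamma_n]$.
\item If $\delta<\kappa$ is zero or a limit ordinal and $n<k<\omega$, then $P(\gamma_{\delta+k})$ injects into $\gamma_{\delta+k+1}$ in $V[\Gamma_n]$.
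\end{enumerate}
\end{lemma}

\begin{proof}
Let $a\in\Gamma_n\cup\{\top\}$ be a limit node. Each member of $x_a$ lies in $x_b$ for almost all $b\prec a$, so by density
\[
 x_a=\bigcup\{x_b:b\in\Gamma_n,\ b\prec a\}.\tag{$*$}
\]

(1) By $(*)$ at level $0$, the set $C$ is unbounded in $\kappa$, and in $\kappa_a$ for each limit node $a\in\Gamma_0$. On the other hand, nothing can be added directly below a successor node of a stem. So successor nodes give isolated points of $C$.

For closure, let $\eta<\kappa$ be a limit ordinal which is not the cardinal of a node in the stem of a given condition. Let $a$ be the first node of the stem, or $\top$, with $\kappa_a>\eta$. By a direct extension we may arrange that all available nodes $b$ directly below $a$ have $\kappa_b>\eta$. This forces $C\cap\eta$ to be bounded in $\eta$. Thus $C$ is closed, and its order type is $\kappa$ by Lemma \ref{regular}.

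(2) The limit node of $\Gamma_0$ at $\gamma_\delta$ is the first member of $\pi_0(a)$ for some limit node $a\in\Gamma_n$. The other $n$ members of $\pi_0(a)$ are successor nodes which follow it consecutively in the stem of a condition in $G_0$. So they follow it consecutively in $\Gamma_0$. Therefore $c^a=\langle\gamma_\delta,\dots,\gamma_{\delta+n}\rangle$ and $|x_a|^V=\gamma_{\delta+n}$. By $(*)$, in $V[\Gamma_n]$ the set $x_a$ is a union of at most $\gamma_\delta$ sets, each of size at most $\gamma_\delta$.

(3) Since $k>n$, the nodes of $\Gamma_0$ at $\gamma_{\delta+k}$ and $\gamma_{\delta+k+1}$ are not in the projection of any limit node of $\Gamma_n$. So there are successor nodes $a\prec b$ in $\Gamma_n$ with $\kappa_a=\gamma_{\delta+k}$ and $\kappa_b=\gamma_{\delta+k+1}$. Apply Corollary \ref{counting}.
\end{proof}

\subsection{Homogeneity of the quotients}

The next lemma is the counterpart of the homogeneity lemma of \cite{cfg}. We need the additional conclusion that the isomorphism preserves all of the intermediate models.

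\begin{lemma}\label{homogeneity}
Let $m\le n$, and let $p=(t,B)$ and $p'=(t',B')$ be conditions in $\PP_n$ with $\pi_m(t)=\pi_m(t')$. There are $q\le^*p$, $q'\le^*p'$ and an isomorphism $\Phi:\PP\downarrow q\to\PP\downarrow q'$ with the following property. If a generic filter containing $q$ has chains $\Gamma_l$, and the generic filter induced from it by $\Phi$ has chains $\Gamma'_l$, then $\Gamma'_m=\Gamma_m$ and $V[\Gamma'_l]=V[\Gamma_l]$ for all $l<\omega$.
\end{lemma}

\begin{proof}
The partition of $\pi_0(t)$ into the sets $\pi_0(a)$ can be read off from $\pi_0(t)$ and $n$, and similarly for $t'$. So there is an order isomorphism $a\mapsto a'$ from $t$ to $t'$ with $\pi_0(a)=\pi_0(a')$. The set $\pi_m(a)$ consists of those members of $\pi_m(t)$ whose cardinals occur in $\pi_0(a)$, so also $\pi_m(a)=\pi_m(a')$.

In particular, if $a\in t$ is a limit node then $c^a=c^{a'}$ and $x_a\cap\lambda_m=x_{a'}\cap\lambda_m$. Choose a type changing map $h_a$ from $a$ to $a'$ which is the identity below $\lambda_m$. Let $\top'=\top$, and let $h_\top$ be the identity.

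Put $\Phi(a)=a'$ for $a\in t\cup\{\top\}$. If $b\in B$ lies directly below $a$, put $\Phi(b)=h_a(b)$. Let
\[
 B^*=\{b\in B:\Phi(b)\in B'\},\qquad Q_n=t\cup B^*,\qquad Q'_n=t'\cup\Phi[B^*].
\]
For $l\ge n$ let $Q_{l+1}=\{b\in\X_{l+1}:\pi(b)\subseteq Q_l\}$, and define $Q'_{l+1}$ from $Q'_l$ in the same way. Extend $\Phi$ to $Q_{l+1}\cup\{\top\}$ by
\[
 \Phi(d,z)=(\Phi(d),z),\qquad\Phi(d,y,z)=(\Phi(d),\Phi(y),z),\qquad\Phi(\top)=\top.
\]
We claim that the following hold for all $l\ge n$.
\begin{enumerate}
\item[(i)] $\Phi$ is an isomorphism from $(Q_l,\prec)$ to $(Q'_l,\prec)$, and $\pi_0(\Phi(b))=\pi_0(b)$.
\item[(ii)] For each limit node $b\in Q_l\cup\{\top\}$, there are a type changing map $h$ from $b$ to $\Phi(b)$ and a $b$-large set $X\subseteq Q_l$ of nodes below $b$, such that $\Phi$ agrees with $h$ on $X$.
\end{enumerate}

Suppose first that $l=n$. The position of a node $b$ relative to a stem which it fits is determined by $\kappa_b$. So $\Phi$ sends the members of $B^*$ directly below $a$ to nodes directly below $a'$, and on these nodes it acts by the isomorphism $h_a$. This gives (i).

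For (ii), take $h=h_b$ if $b\in t\cup\{\top\}$. If $b\in B^*$ lies directly below $a$, take $h=h_a\restriction x_b$. In both cases $B$ is $b$-large and $B'$ is $\Phi(b)$-large. So we may let $X$ consist of those $d\in B$ below $b$ which are above all members of $t$ below $b$ and satisfy $h(d)\in B'$.

In passing from $l$ to $l+1$, clause (i) follows directly from the definitions of nodes and of $\prec$. For (ii), let $h$ and $X$ work for $b^-$. Then the union of $h$ with the identity on $z_b$, and the set $\{d\prec b:\pi(d)\subseteq X\}$, work for $b$. This proves the claim.

By (ii), $q=(t,B^*)$ and $q'=(t',\Phi[B^*])$ are conditions. By (i) and (ii), for every limit node $b\in Q_l\cup\{\top\}$, a set $E\subseteq Q_l$ is $b$-large if and only if $\Phi[E]$ is $\Phi(b)$-large. A condition $(u,E)\in\PP_l$ extends $q$ exactly when $u\cup E\subseteq Q_l$ and $t\subseteq\pi_n(u)$, and similarly for $q'$. Since $\Phi$ commutes with the projections between levels $l\ge n$, the map
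\[
 (u,E)\mapsto(\Phi[u],\Phi[E])
\]
is an isomorphism from $\PP\downarrow q$ to $\PP\downarrow q'$.

For $l\ge n$ we have $\Gamma'_l=\Phi[\Gamma_l]$. For $l\le n$, since type changing maps commute with $\pi$, we have
\[
 \Gamma'_l=\pi_l(t')\cup\{h_{a(d)}(d):d\in\Gamma_l\setminus\pi_l(t)\},
\]
where $a(d)$ is the least $a\in t\cup\{\top\}$ with $\kappa_a>\kappa_d$. In both cases $\Gamma'_l\in V[\Gamma_l]$, and symmetrically $\Gamma_l\in V[\Gamma'_l]$. For $l=m$ the displayed formula gives $\Gamma'_m=\Gamma_m$.
\end{proof}

Note that $\PP\in V_\Omega$. Let $\mathcal Z=\langle (V[\Gamma_l])_\Omega:l<\omega\rangle$.

\begin{corollary}\label{definable}
If a set $X\subseteq V$ is definable in $V[G]$ from $\mathcal Z$, $\Gamma_m$ and parameters in $V$, then $X\in V[\Gamma_m]$.
\end{corollary}

\begin{proof}
Let $\varphi$ be a sentence of the forcing language for $\PP$ which mentions only check names and the canonical names for $\mathcal Z$ and $\Gamma_m$. Suppose that $k\ge m$ and that $p\in\PP_k$ forces $\varphi$. We claim that $p^{(m)}$, as a condition in $\PP$, also forces $\varphi$.

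If not, there is $q\le p^{(m)}$ of some level $n\ge k$ which forces $\neg\varphi$. Then $q^{(m)}\le\pi_m(q)\le p^{(m)}$. Let $r\in\PP_m$ be an $(n-m)$-padded extension of $q^{(m)}$. By Corollary \ref{reduction}, $p$ and $q$ have extensions in $\PP_n$ whose stems both project to $\stem(r)$. Lemma \ref{homogeneity} now gives two generic filters, one containing $p$ and the other containing $q$, which produce the same model and the same values of $\mathcal Z$ and $\Gamma_m$. This is a contradiction.

It follows that the members of $\PP_m$ which decide $\varphi$ are dense in $\PP_m$. So the truth value of $\varphi$ in $V[G]$ is computed from $G_m$ and the forcing relation of $V$. Applying this to the instances of the definition of $X$, we get $X\in V[G_m]=V[\Gamma_m]$.
\end{proof}

\section{The main theorem}

\begin{theorem}\label{main}
Assume ZFC, and suppose that there is a huge cardinal. Then some generic extension contains a transitive model of ZF in which the following hold.
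\begin{enumerate}
\item For every infinite cardinal $\eta$, the set $P(\eta)$ is a countable union of sets of cardinality $\eta$.
\item Every set is a countable union of well-orderable sets.
\item Every infinite cardinal has cofinality $\omega$.
\end{enumerate}
\end{theorem}

\begin{proof}
We keep the notation of the previous section. It remains to collapse the ordinals below $\gamma_\omega$, to define the choiceless model, and to truncate it.

In $V[G]$ let $\CC$ be the poset of finite partial functions $f$ on $\omega\times\omega$ with $f(k,i)<\gamma_k$. Let $\CC_m$ consist of the conditions with domain contained in $m\times\omega$, and note that $\CC_m\in V$. Let $g$ be a $\CC$-generic function over $V[G]$, and let $g_m=g\restriction(m\times\omega)$. Put
\[
 W^m=V[\Gamma_m][g_m],\qquad\mathcal W=\langle (W^m)_\Omega:m<\omega\rangle.
\]
The models $W^m$ satisfy ZFC and increase with $m$. In $W^0=V[\Gamma_0]$ the cardinal $\kappa$ is regular.

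Let $\mathcal D_m$ be the class of sets definable in $V[G][g]$ from $\mathcal W$, a member of $V$, and a member of $(W^m)_\Omega$. Every member of $W^m$ is the value of a name in $V$, so the last parameter can always be taken to be $(\Gamma_m,g_m)$. Let $N$ be the class of sets which are hereditarily in $\bigcup_m\mathcal D_m$.

By a theorem of Laver \cite{laver}, found independently by Woodin, a model of ZFC is definable in each of its set generic extensions from one of its own elements. Together with reflection, this shows that the relation ``$x\in\mathcal D_m$'' and the class $N$ are definable from $\mathcal W$ and a member of $V$. The usual proof for HOD now shows that $N$ is a transitive model of ZF. Clearly $W^m\subseteq N\cap\mathcal D_m$.

\begin{claim}\label{ordinals}
Every set of ordinals in $\mathcal D_m$ belongs to $W^m$.
\end{claim}

\begin{proof}
Let $X\subseteq\theta$ be defined by a formula $\varphi$ from $\mathcal W$, $\Gamma_m$, $g_m$ and a member of $V$. Consider the automorphisms of $\CC$ which permute the possible values at finitely many coordinates $(k,i)$ with $k\ge m$. They change $g$ in only finitely many places, so they preserve every $W^l$, and they also preserve $g_m$. Given $f\in\CC$ and an extension $f'$ of $f\restriction(m\times\omega)$, one of these automorphisms makes $f$ compatible with $f'$. So if $f$ forces $\varphi(\eta)$, then $f\restriction(m\times\omega)$ does too. Thus $X$ is computed from $g_m$ and
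\[
 R=\{(\eta,f)\in\theta\times\CC_m:V[G]\models\text{``}f\Vdash_{\CC}\varphi(\eta)\text{''}\}.
\]
The poset $\CC$ is definable from $\Gamma_m$. Also $(W^l)_\Omega$ is the set of values of the $\CC_l$-names in $(V[\Gamma_l])_\Omega$, so a name for $\mathcal W$ is definable from $\mathcal Z$ and $\CC$. By Corollary \ref{definable}, $R\in V[\Gamma_m]$.
\end{proof}

\begin{claim}\label{unions}
In $N$ every set is a countable union of well-orderable sets.
\end{claim}

\begin{proof}
Let $x\in N$. The sequence $\langle x\cap\mathcal D_m:m<\omega\rangle$ is definable from $x$, $\mathcal W$ and a member of $V$. So it belongs to $N$, and its union is $x$.

Fix $m$. By reflection there is $\theta$ such that every member of $x\cap\mathcal D_m$ is definable in some $(V[G][g])_\beta$ with $\beta<\theta$, from $\mathcal W$, $\Gamma_m$, $g_m$ and a member of $V_\theta$. Using a well-ordering of $V_\theta$ which lies in $V$, order $x\cap\mathcal D_m$ by first definitions. This well-ordering belongs to $N$.
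\end{proof}

\begin{claim}\label{specker}
In $N$, the ordinal $\kappa$ is a limit cardinal. For every infinite cardinal $\eta<\kappa$ of $N$, the model $N$ satisfies $\SP(\eta)$ and has no injection of $\eta^+$ into $P(\eta)$.
\end{claim}

\begin{proof}
Let $\delta<\kappa$ be zero or a limit ordinal, and let $m<k<\omega$. Every subset of $\gamma_{\delta+k}$ in $W^m$ has a name coded by a subset of $\gamma_{\delta+k}\times\CC_m$ in $V[\Gamma_m]$. By Lemma \ref{structure}(3),
\[
 W^m\models\text{``$P(\gamma_{\delta+k})$ injects into $\gamma_{\delta+k+1}$''}.\tag{$**$}
\]
So $\gamma_{\delta+\omega}$ is a cardinal in every $W^m$. By Claim \ref{ordinals} it is a cardinal in $N$, and hence $\kappa$ is a limit cardinal of $N$.

Given $\eta$, let $\delta=0$ if $\eta<\gamma_\omega$. Otherwise let $\delta$ be the largest limit ordinal with $\gamma_\delta\le\eta$. Since $C$ is closed, this ordinal exists and $\eta<\gamma_{\delta+k}$ for all large $k<\omega$. In $N$, every $\gamma_{\delta+k}$ injects into $\eta$. This follows from the choice of $g$ if $\delta=0$, and from Lemma \ref{structure}(2) otherwise.

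Let $A_m=P(\eta)\cap W^m$. By $(**)$ and the preceding paragraph, $A_m$ injects into $\eta$ in $N$. It contains all singletons, so its cardinality in $N$ is exactly $\eta$. By Claim \ref{ordinals} we have $A_m=P(\eta)\cap\mathcal D_m$. So $\langle A_m:m<\omega\rangle$ belongs to $N$ and has union $P(\eta)^N$.

Finally, a well-ordered sequence of subsets of $\eta$ in $N$ is coded by a set of ordinals. Its range is therefore contained in a single $A_m$, and has size at most $\eta$.
\end{proof}

Let $\Theta$ be the least uncountable limit cardinal of $N$ which is regular in $W^0$. By Lemma \ref{regular} and Claim \ref{specker}, $\Theta\le\kappa$. Our final model is $N_\Theta$. From now on successor cardinals are computed in $N$.

Let $H(\alpha)$ be the least ordinal which does not inject into $N_\alpha$ in $N$. The function $H\restriction\Theta$ is in $\mathcal D_0$, so it belongs to $W^0$ by Claim \ref{ordinals}.

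\begin{claim}\label{hartogs}
$H(\alpha)<\Theta$ for all $\alpha<\Theta$.
\end{claim}

\begin{proof}
We work in $N$ and use induction on $\alpha$. The case $\alpha=0$ is trivial.

For the successor step, let $\eta=\max(H(\alpha),\omega)<\Theta$. By Claim \ref{unions}, write $N_\alpha=\bigcup_kY_k$ with each $Y_k$ well-orderable. Each $Y_k$ then injects into $\eta$. Let $\langle y_\xi:\xi<\nu\rangle$ be a sequence of distinct subsets of $N_\alpha$. For each $k$, list the distinct sets of the form $y_\xi\cap Y_k$ in order of first appearance. By Claim \ref{specker} this list has length less than $\eta^+$. Let $e_\xi(k)$ be the position of $y_\xi\cap Y_k$ in it. Then $\xi\mapsto e_\xi$ is an injection of $\nu$ into $P(\omega\times\eta^+)$. A second use of Claim \ref{specker} gives $\nu<\eta^{++}$. Hence $H(\alpha+1)\le\eta^{++}<\Theta$.

If $\alpha$ is a limit ordinal, then $\beta=\sup_{\alpha'<\alpha}H(\alpha')$ is below $\Theta$, because $H\restriction\Theta\in W^0$ and $\Theta$ is regular there. An injective well-ordered sequence of members of $N_\alpha$ splits according to rank into $\alpha$ subsequences, each of order type less than $\beta$. So its length injects into $\alpha\times\beta$, and $H(\alpha)\le\max(\alpha,\beta)^+<\Theta$.
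\end{proof}

\begin{claim}
$N_\Theta$ is a model of ZF.
\end{claim}

\begin{proof}
Only Replacement needs an argument. Fix a formula $\psi$ and $\alpha<\Theta$. Let $R$ be the set of ranks of those $w$ such that, for some $y,z\in N_\alpha$, the set $w$ is the unique solution of $\psi(w,y,z)$ in $N_\Theta$. It suffices to show that $R$ is bounded in $\Theta$.

In $N$, the set $R$ is the image of a subset of $N_\alpha\times N_\alpha$. Taking preimages of points gives an injection of $R$ into $N_{\alpha+\omega}$. So $\ot(R)<H(\alpha+\omega)<\Theta$. Moreover $R\in\mathcal D_0$, and so $R\in W^0$. Since $\Theta$ is regular in $W^0$, the set $R$ is bounded.
\end{proof}

The witnesses given by Claims \ref{unions} and \ref{specker} for sets in $N_\Theta$ have rank below $\Theta$. So clauses (1) and (2) of the theorem hold in $N_\Theta$.

For (3), every successor cardinal of $N_\Theta$ is singular by (1), as explained in the introduction. By the minimality of $\Theta$, every uncountable limit cardinal of $N_\Theta$ is singular in $W^0$, and hence in $N_\Theta$. The cofinality of an infinite cardinal is an infinite regular cardinal, so it is always $\omega$.
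\end{proof}

Two questions are left open by this work.
\begin{itemize}
\item Can a model of ``$\SP(\eta)$ for every aleph $\eta$'' be obtained from a proper class of supercompact cardinals?
\item Is this statement strictly stronger in consistency strength than ``every uncountable cardinal is singular''?
\end{itemize}

\begin{thebibliography}{99}

\bibitem{apter-gitik} A. W. Apter and M. Gitik, \emph{Some results on Specker's problem}, Pacific J. Math. 134 (1988), 227--249.

\bibitem{busche-schindler} D. Busche and R. Schindler, \emph{The strength of choiceless patterns of singular and weakly compact cardinals}, Ann. Pure Appl. Logic 159 (2009), 198--248.

\bibitem{cfg} J. Cummings, S. D. Friedman and M. Golshani, \emph{Collapsing the cardinals of HOD}, J. Math. Log. 15 (2015); arXiv:1601.03482.

\bibitem{feferman-levy} S. Feferman and A. Levy, \emph{Independence results in set theory by Cohen's method II}, Notices Amer. Math. Soc. 10 (1963), 593.

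\bibitem{foreman-woodin} M. Foreman and W. H. Woodin, \emph{The generalized continuum hypothesis can fail everywhere}, Ann. of Math. 133 (1991), 1--35.

\bibitem{gitik-singular} M. Gitik, \emph{All uncountable cardinals can be singular}, Israel J. Math. 35 (1980), 61--88.

\bibitem{gitik-regular} M. Gitik, \emph{Regular cardinals in models of ZF}, Trans. Amer. Math. Soc. 290 (1985), 41--68.

\bibitem{ghk} M. Gitik, Y. Hayut and A. Karagila, \emph{The first measurable can be the first inaccessible cardinal}, arXiv:2401.02757.

\bibitem{hayut-karagila} Y. Hayut and A. Karagila, \emph{Critical cardinals}, Israel J. Math. 236 (2020), 449--472.

\bibitem{laver} R. Laver, \emph{Certain very large cardinals are not created in small forcing extensions}, Ann. Pure Appl. Logic 149 (2007), 1--6.

\bibitem{mitchell} W. J. Mitchell, \emph{Sets constructible from sequences of ultrafilters}, J. Symbolic Logic 39 (1974), 57--66.

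\bibitem{radin} L. B. Radin, \emph{Adding closed cofinal sequences to large cardinals}, Ann. Math. Logic 22 (1982), 243--261.

\bibitem{saveliev} D. I. Saveliev, \emph{A note on singular cardinals in set theory without choice}, arXiv:0709.2436.

\bibitem{specker} E. Specker, \emph{Zur Axiomatik der Mengenlehre (Fundierungs- und Auswahlaxiom)}, Z. Math. Logik Grundlagen Math. 3 (1957), 173--210.

\end{thebibliography}

\end{document}
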